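# Malle's conjecture for nilpotent groups in the absence of roots of unity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the strong form of Malle's conjecture, with an explicit leading constant, for every transitive nilpotent group of odd order over $\mathbb Q$. More generally, we prove it for a nilpotent group over a number field $k$ whenever $\mu_\ell\not\subset k$, where $\ell$ is the order of the elements of minimal index. For all nilpotent groups over all number fields we prove Malle's upper bound with the conjectured power of $\log X$. The results are unconditional.

## 1. Introduction

Let $k$ be a number field with absolute Galois group $G_k$, and let $G\le S_n$ be a nontrivial transitive group. The index of $g\in G$ is $n$ minus the number of orbits of $g$. Let $a$ be the least index of a nonidentity element, and let $C$ be the set of elements of index $a$. Let $b$ be the number of orbits of the cyclotomic action of $G_k$ on the conjugacy classes in $C$.

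Let $N_k(G,X)$ count the degree $n$ extensions of $k$ with Galois group $G$ and discriminant of norm at most $X$. Malle [M] conjectured that
$$N_k(G,X)\sim c(k,G)\,X^{1/a}(\log X)^{b-1},\qquad c(k,G)>0. \tag{1.1}$$
This fails for some solvable groups [Kl1], but it is expected for nilpotent groups.

### Previous results for nilpotent groups

- Klüners–Malle [KM] and Alberts [A] proved the upper bound $X^{1/a+\epsilon}$. Klüners [Kl2] and Koymans–Pagano [KP] replaced $X^\epsilon$ by a power of $\log X$, whose exponent in general exceeds $b-1$.
- Asymptotic formulas were proved by Wright [W] for abelian groups, by Koymans–Pagano [KP] for regular representations with $C$ central, and by Fouvry–Koymans [FKo] for nonic Heisenberg fields. Alberts, Lemke Oliver, Wang and Wood [ALWW] treated all nilpotent $G$ with $\langle C\rangle$ abelian.
- For nonabelian $\langle C\rangle$, Shankar–Varma [SV] treated octic $D_4$-fields over $\mathbb Q$. Alberts–Bucur [AB] treated certain further $2$-groups and products built from them, without determining the exponent of $\log X$. Under a Lindelöf-type hypothesis they did the same whenever $C$ is covered by abelian normal subgroups, for instance in nilpotency class $2$.

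### New results

From now on $G$ is nilpotent. A nontrivial power of $g\in C$ has the same orbits as $g$, so $g$ has prime order $\ell$. The action of $G$ is a product of actions of its Sylow subgroups, so $a/n\in\mathbb Z[1/\ell]\cap(0,1)$. This determines $\ell$. Thus $C$ lies in a single Sylow subgroup $\Gamma$.

For a homomorphism $f:G_{k_v}\to G$, let $\mathrm{ht}_v(f)$ be the $a$-th root of the norm of the discriminant of the associated étale algebra. At infinite places put $\mathrm{ht}_v=1$. For $\varphi:G_k\to G$, let $\mathrm{ht}(\varphi)$ be the product of the local heights. For $N\trianglelefteq\Gamma$ and a surjection $\psi:G_k\to G/N$, put
$$\Phi_\psi(s)=|N|\prod_v\frac1{|N|}\sum_{\substack{f:G_{k_v}\to G\\ f\text{ lifts }\psi}}\mathrm{ht}_v(f)^{-s}.$$

**Theorem A.** *Suppose that $\mu_\ell\not\subset k$. Then*
$$\#\{\varphi\in\mathrm{Sur}(G_k,G):\mathrm{ht}(\varphi)\le X\}\sim\Big(\sum_{\psi\in \mathrm{Sur}(G_k,G/\langle C\rangle)}c_\psi\Big)X(\log X)^{b-1},$$
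*where $c_\psi=\lim_{s\to1^+}(s-1)^b\Phi_\psi(s)/(b-1)!$. The sum converges and is positive.*

Each isomorphism class of fields corresponds to $[N_{S_n}(G):C_{S_n}(G)]$ surjections, so Theorem A gives (1.1). In particular, **(1.1) holds over $\mathbb Q$ for every transitive nilpotent group of odd order.**

**Theorem B.** *For every number field $k$ and every transitive nilpotent group $G\neq1$,*
$$N_k(G,X)\ll X^{1/a}(\log X)^{b-1}.$$

For example, the number of Galois extensions of $\mathbb Q$ with the Heisenberg group of order $27$ is asymptotic to a constant times $X^{1/18}(\log X)^4$. The bound in [KP] is $O(X^{1/18}(\log X)^{12})$. When $\mu_\ell\subset k$, which includes all $2$-groups, we prove only the upper bound.

### Method

Following Fouvry and Klüners [FK], Klys [K] expands local solvability conditions into characters and shows that every term with two "linked" variables oscillates. In his setting of odd order characters, reciprocity cannot make $\chi_p(q)$ cancel against $\chi_q(p)$.

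We prove a version of this principle in every nilpotency class. If a bounded number of ramified primes vary, then the Frobenius elements at all ramified primes become jointly equidistributed (Proposition 5.1). Linked pairs are replaced by tuples of primes with a nonvanishing iterated commutator.

Presentations by local relations go back to Koch [Ko] and underlie the parametrization in [KP]. Boston and Ellenberg [BE] proposed that such relations behave randomly. Differencing over boxes of primes is an idea from Smith's work [Sm], which we implement with Host–Kra cube groups [HK].

## 2. Standard results

We write $|p|$ for the norm of an ideal $p$, and $e(t)=\exp(2\pi it/\ell)$ for $t\in\mathbb F_\ell$. Put $\delta=1$ if $\mu_\ell\subset k$, and $\delta=0$ otherwise.

Let $T$ be a finite set of places containing those above $\ell\infty$. Let $G_T$ be the Galois group of the maximal extension unramified outside $T$. For a finite $\mathbb F_\ell[G_T]$-module $M$, put $M^*=\mathrm{Hom}(M,\mu_\ell)$. Let $\mathrm{Sha}_T(M)\subset H^1(G_T,M)$ consist of the classes that are trivial at every place of $T$.

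**Duality** [NSW, Chapters VII–VIII]. The images of $H^1(G_T,M)$ and $H^1(G_T,M^*)$ in the local cohomology at $T$ are exact annihilators under the sum of the local Tate pairings. At a finite place $v\nmid\ell$ where $M$ is unramified, the unramified classes are exact annihilators. The Greenberg–Wiles formula, written in terms of cocycles, is
$$\frac{|Z^1(G_T,M)|}{|M|}=\frac{|\mathrm{Sha}_T(M^*)|}{|H^0(k,M^*)|}\prod_{v\in T}\frac{|Z^1(G_{k_v},M)|}{|M|}. \tag{2.1}$$

**Enlarging $T$.** There is a finite $T^+\supset T$ such that every class in $\mathrm{Sha}_{T^+}(M)$ is trivial at all places. The added primes may be chosen outside any given finite set. Indeed, $\mathrm{Sha}_{T^+}(M)$ lies in the finite group $\mathrm{Sha}_T(M)$. By Chebotarev's theorem, a class in this group that is nontrivial at one place is nontrivial at infinitely many.

**Siegel–Walfisz.** Fix $A,B,D$. Let $E/k$ be Galois of degree at most $D$, and suppose the product of its ramified primes has norm at most $(\log u)^B$. Then every nontrivial irreducible character of $\mathrm{Gal}(E/k)$ satisfies
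$$\sum_{|p|\le u,\ p\text{ unramified}}\chi(\mathrm{Frob}_p)\ll u(\log u)^{-A}. \tag{2.2}$$
This is the effective Chebotarev theorem [LO], combined with the bounds of Stark [St] and Siegel for the exceptional zero.

## 3. A random presentation

Let $\Pi,\Pi_T,\Pi_v$ be the maximal pro-$\ell$ quotients of $G_k,G_T,G_{k_v}$. If the action on $M$ is through an $\ell$-group, then cocycles with values in $M$ factor through these quotients.

Fix a finite set $S$ containing the places above $|G|\infty$ with $\mathrm{Sha}_S(\mathbb F_\ell)=\mathrm{Sha}_S(\mu_\ell)=0$. This is possible because everywhere locally trivial classes vanish for these two modules. From now on $T$ denotes a finite set containing $S$. Let
$$P=\{p\notin S:|p|\equiv1\bmod\ell\}.$$

Choose *local generators* of each $\Pi_v$ as follows. For $v\in S$, take a minimal generating set. For $p\in P$, take a Frobenius $\sigma_p$ and an inertia generator $\tau_p$, with defining relation $\sigma_p\tau_p\sigma_p^{-1}=\tau_p^{|p|}$. At the remaining primes take only a Frobenius $\sigma_p$. Let $d_v$ be the number of local generators at $v$.

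Since $\mathrm{Sha}_S(\mathbb F_\ell)=0$, the local generators at $S$ generate $\Pi_S$. Choose a minimal generating set among them. Call its elements, together with all the $\tau_p$, *basic*. Call the other local generators *targets*. By (2.1),
$$\dim H^1(G_T,\mathbb F_\ell)=1-\delta+\sum_{v\in T}(d_v-1).$$
Hence the basic generators at $T$ minimally generate $\Pi_T$, for any choice of decomposition groups, and
$$\#\{\text{targets at }T\}=|T|-1+\delta. \tag{3.1}$$

Let $F_T$ be the free pro-$\ell$ group on symbols $\tilde s$, one for each basic generator $s$ at $T$. Put $F=\varprojlim F_T$, where the transition maps kill the extra generators. We regard maps on $F_T$ as maps on $F$. Now make two rounds of random choices.

1. **Markings.** Independently for each $v$, conjugate a fixed embedding $G_{k_v}\to G_k$ by a Haar random $w_v\in G_k$, obtaining $\iota_v$. For $p\in P$, also replace $\tau_p$ by its power with an independent uniform exponent in $\{1,\dots,\ell-1\}$. The rule $\tilde s\mapsto\iota_v(s)$ defines a surjection $\pi:F\to\Pi$. It induces surjections $F_T\to\Pi_T$, whose kernels we call $R_T$.
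2. **Lifts.** Given the markings, choose independently for each target $t$, at a place $v$, a Haar random element $\tilde t\in\pi^{-1}(\iota_v(t))$.

We usually omit $\iota_v$. Let $\mathcal D_T$ denote the following data at the places of $T$: the exponents, the images of the $w_v$ in $\Pi_T$, and the images of the $\tilde t$ in $F_T$.

**Lemma 3.1.** *Let $p\in P\setminus T$, and put $R=R_{T\cup\{p\}}$ and $V=\ker(F_{T\cup\{p\}}\to F_T)$. Condition on $\mathcal D_T$.*

*(a) The marking of $p$ has its original distribution. Given this marking, the images of the $w_v$ $(v\in T)$ in $\Pi_{T\cup\{p\}}$ are independent and uniform on cosets of $\pi(V)$.*

*(b) Given all markings, the images in $F_{T\cup\{p\}}$ of $\tilde\sigma_p$ and of the lifts $\tilde t$ at $T$ are independent. The first is uniform on a coset of $R$. The others are uniform on cosets of $R\cap V$.*

*Proof.* For $T'\supset T$, the kernel of $\Pi_{T'}\to\Pi_T$ is normally generated by the new $\tau_q$. Hence $R_{T'}\to R_T$ is surjective. Given the markings, the image of each $\tilde t$ in $F_T$ is therefore uniform on its fibre over $\Pi_T$. For targets at $T$, this law depends only on the part of the markings recorded in $\mathcal D_T$. Conditioning on these images thus reveals nothing more about the markings. Both assertions follow by conditioning Haar measures on quotients. ∎

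**Lemma 3.2.** *A homomorphism $x:F_T\to H$ to a finite $\ell$-group factors through $\Pi_T$ if and only if, for every $v\in T$, the assignment $s\mapsto x(\tilde s)$ on the local generators extends to a homomorphism $\Pi_v\to H$.*

*Proof.* Necessity is clear. For sufficiency, let $H_1\subset H$ be central of order $\ell$. By induction, $x\bmod H_1$ comes from some $\bar\varphi:\Pi_T\to H/H_1$. This lifts locally to $H$ at the places of $T$ by hypothesis, and elsewhere because it is unramified.

The map $H^2(k,\mathbb F_\ell)\to\prod_vH^2(k_v,\mathbb F_\ell)$ is injective, by restriction to $k(\mu_\ell)$ and the Hasse principle for the Brauer group. So $\bar\varphi$ lifts to $\varphi:\Pi_{T'}\to H$ for some finite $T'\supset T$.

Characters $\Pi_{T'}\to H_1$ take arbitrary values on the basic generators. After twisting, $\varphi$ therefore agrees with $x$ on the basic generators at $T$ and kills the others. ∎

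## 4. Varying one prime

Fix $D$ sufficiently large in terms of $G$. A *test function for $T$* is a class function $f$ on a group $\mathrm{Gal}(E/k)$ such that:

- $E\supset k(\mu_\ell)$ is unramified outside $T$, and $\mathrm{Gal}(E/k)$ is supersolvable of order at most $D$;
- $f$ is supported on $\mathrm{Gal}(E/k(\mu_\ell))$, has mean zero, and satisfies $|f|\le1$.

A finite set $\mathcal P\subset P$ is *$\varepsilon$-uniform for $T$* if every test function satisfies
$$\Big|\sum_{p\in\mathcal P\setminus T}f(\mathrm{Frob}_p)\Big|\le\varepsilon|\mathcal P|.$$

Condition on $\mathcal D_T$. Let $\rho:F_T\to H$ be a surjection onto a finite $\ell$-group. Let $M$ be an $\mathbb F_\ell[H]$-module generated by an element $m$, with $\ell|H||M|\le D$. For $p\in P\setminus T$, let $\xi_p:F\to M$ be the cocycle with $\xi_p(\tilde\tau_p)=m$ that vanishes on the other free generators. For each target $t$ at $T$, let $\lambda_t:M\to\mathbb F_\ell$ be linear.

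**Proposition 4.1.** *Assume one of the following:*

- *$\delta=0$, and some $\lambda_t\ne0$;*
- *$\delta=1$, and $\lambda_{\sigma_q}\ne0$ for some $q\in T\setminus S$ with $\rho(\tilde\tau_q)=1$.*

*If $\mathcal P$ is $\varepsilon$-uniform for $T$, then for every $\beta:H\to\mathbb C$ with $|\beta|\le1$,*
$$\Big|\sum_{p\in\mathcal P\setminus T}\mathbb E\Big[\beta(\rho(\tilde\sigma_p))\,e\Big(\sum_t\lambda_t(\xi_p(\tilde t))\Big)\Bigm|\mathcal D_T\Big]\Big|\le|H|\,\varepsilon|\mathcal P|.$$

*Proof.* Put $H_0=\rho(R_T)$ and $\bar H=H/H_0$. Then $\rho$ induces $\bar\rho:\Pi_T\to\bar H$. For $h\in\bar H$, let $M_h$ be the largest quotient module of $M$ on which $H_0$ acts trivially and in which $hm=m$. It is a Galois module.

Choose $T^+$ as in §2 for all the modules $M_h^*$, adding no primes of $\mathcal P$. Put $\lambda_t=0$ for the new targets. It suffices to prove the estimate conditional on $\mathcal D_{T^+}$.

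Fix $h$, and let $I_p$ be the part of the expectation coming from the event $\bar\rho(\sigma_p)=h$. We show that $I_p=f(\mathrm{Frob}_p)$ for a test function $f$, possibly zero. We use Lemma 3.1 and its notation with $T^+$ in place of $T$.

*Step 1: averaging over the lifts.* Averaging over $\tilde\sigma_p$ replaces $\beta(\rho(\tilde\sigma_p))$ by the mean $\bar\beta$ of $\beta$ on the coset $h$.

The restriction of $\xi_p$ to $V$ is an equivariant homomorphism onto $M$. The normal subgroup $R\cap V$ contains $[R,V]$ and $\tilde\sigma_p\tilde\tau_p\tilde\sigma_p^{-1}\tilde\tau_p^{-|p|}$. So the submodule $\xi_p(R\cap V)$ contains $(H_0-1)M$ and $(\rho(\tilde\sigma_p)-1)m$. It therefore contains $\ker(M\to M_h)$.

By Lemma 3.1(b), all the $I_p$ vanish unless every $\lambda_t$ factors through $M_h$. We may thus replace $M$ by $M_h$.

Let $E_0$ be the field cut out by $\bar\rho$ and $\mu_\ell$. Then $\mathrm{Gal}(E_0/k)=\bar H\times\mathrm{Gal}(k(\mu_\ell)/k)$. If $\delta=0$, the second factor has order prime to $\ell$ and no invariants on $M^*$. Hence
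$$H^1(k,M^*)\to \mathrm{Hom}(G_{E_0},M^*)\ \text{ is injective if }\delta=0. \tag{4.1}$$
In that case $\mathrm{Sha}_{T^+}(M^*)=0$ and $H^0(k,M^*)=0$.

*Step 2: a functional on local cocycles.* Let $\mathcal Z=\bigoplus_{v\in T^+}Z^1(\Pi_v,M)$. For $z\in\mathcal Z$, let $z^F$ be the cocycle on $F_{T^+}$ with $z^F(\tilde s)=z(s)$ for basic $s$. Define
$$L(z)=\big(z(t)-z^F(\tilde t)\big)_{t},\qquad\Lambda(z)=\sum_t\lambda_t(L(z)_t),$$
where $t$ runs over the targets at $T^+$. These maps are determined by $\mathcal D_{T^+}$. By Lemma 3.2 applied to $M\rtimes\bar H$, the kernel of $L$ is the image of the injective restriction map $Z^1(\Pi_{T^+},M)\to\mathcal Z$.

We claim that $\Lambda\ne0$. If $\delta=0$, then (2.1) shows that $\ker L$ has index $|M|^{|T^+|-1}$. By (3.1), $L$ is surjective, which proves the claim. If $\delta=1$, take $z$ supported at $q$ and unramified there. Then $z^F=0$, so $\Lambda(z)=\lambda_{\sigma_q}(z(\sigma_q))$, and $z(\sigma_q)$ is arbitrary.

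*Step 3: a Galois cocycle.* As $hm=m$, there is a cocycle on $\Pi_p$ sending $\tau_p$ to $m$. Every class in $\mathrm{Sha}_{T^+}(M^*)$ is trivial at $p$. By duality there is therefore a cocycle
$$\xi'\in Z^1(\Pi_{T^+\cup\{p\}},M),\qquad \xi'(\tau_p)=m.$$
Choose it in terms of $\mathcal D_{T^+}$ and the marking of $p$ only. Put $z_p=(\xi'\circ\iota_v)_{v\in T^+}$. Comparing values on free generators gives $\xi_p=\xi'\circ\pi-z_p^F$. Hence
$$\sum_t\lambda_t(\xi_p(\tilde t))=\Lambda(z_p).$$

*Step 4: averaging over the markings at $T^+$.* Replacing $w_v$ by $uw_v$, with $u\in\pi(V)$, changes $\xi'\circ\iota_v$ by the coboundary $g\mapsto(1-g)\xi'(u)$. Also $\xi'(\pi(V))=M$. By Lemma 3.1(a), all the $I_p$ vanish unless $\Lambda$ kills all local coboundaries. Assume that it does.

Then $\Lambda$ is a nonzero functional on $\bigoplus_{v\in T^+}H^1(k_v,M)$ that kills the global classes. By duality,
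$$\Lambda(z)=\sum_{v\in T^+}\mathrm{inv}_v(z_v\cup y)$$
for a nonzero class $y\in H^1(G_{T^+},M^*)$ independent of $p$. Fix a cocycle representing $y$. At the places of $T^+\setminus T$, the functional $\Lambda$ kills the unramified cocycles. So $y$ is unramified outside $T$.

Moreover $y|_{G_{E_0}}\neq0$. For $\delta=0$ this is (4.1). For $\delta=1$, Step 2 shows that $y$ is ramified at $q$, whereas $E_0$ is not.

*Step 5: reciprocity.* Fix an identification $\mu_\ell\cong\mathbb F_\ell$. Global reciprocity and the formula for the tame symbol give
$$\Lambda(z_p)=-\mathrm{inv}_p(\xi'\cup y)=\kappa\cdot y(\sigma_p)(m).$$
Here $\kappa\in\mathbb F_\ell^\times$ scales inversely with the exponent chosen for $\tau_p$. So $\kappa$ is uniform given $w_p$.

Let $E$ be cut out by $y$, $\bar\rho$ and $\mu_\ell$. Its Galois group embeds in $M^*\rtimes\mathrm{Gal}(E_0/k)$. This group is supersolvable, since $\bar H$ is an $\ell$-group and the cyclotomic factor acts by scalars. We obtain $I_p=f(\mathrm{Frob}_p)$, where $f$ is the average, over conjugation and over $\kappa$, of
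$$\sigma\longmapsto\bar\beta\cdot\mathbf 1[\sigma\text{ fixes }\mu_\ell,\ \bar\rho(\sigma)=h]\cdot e(\kappa\, y(\sigma)(m)).$$

The group $y(G_{E_0})$ is a nonzero submodule of $M^*$. It does not annihilate $m$, because $m$ generates $M$. So $y(\sigma)(m)$ is equidistributed on each coset of $G_{E_0}$, and $f$ has mean zero. Summing over $h$ finishes the proof. ∎

## 5. Varying several primes

Let $c$ be the nilpotency class of $\Gamma$. Let $g_1,\dots,g_r\in\Gamma$ be elements of order $\ell$ that generate a normal subgroup $N$. Assume that each value in this list occurs at least $c+1$ times.

Let $0<\varepsilon\le1$, and let $\mathcal P_1,\dots,\mathcal P_r\subset P\setminus T$ be disjoint finite sets of size at least $1/\varepsilon$. Assume that each is $\varepsilon$-uniform for every set obtained from $T$ by adding at most $2r$ primes of $\bigcup\mathcal P_i$. Write $\mathbb E_{\mathbf p}$ for the average over $\mathbf p=(p_i)\in\prod\mathcal P_i$. We call the $p_i$ *sources*. Put $\theta=2^{-c-1}$. In this section $K_1$ and the implied constants depend only on $k,S,G,r$.

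Condition on $\mathcal D_T$ and fix a homomorphism $x:F_T\to\Gamma$. Let $x_{\mathbf p}:F\to\Gamma$ agree with $x$ on the free generators at $T$, send $\tilde\tau_{p_i}$ to $g_i$, and kill the other free generators.

Take functions $f_t:\Gamma\to\mathbb C$ for the targets $t$ at $T$, and $f_i:\Gamma\to\mathbb C$ for the targets $\sigma_{p_i}$. They are bounded by $1$ and do not depend on $\mathbf p$. Write $f^\flat$ for the average of $f$ over cosets of $N$.

**Proposition 5.1.** *If $\delta=1$, assume that these functions are constant on cosets of $N$, except possibly the $f_{\sigma_q}$ with $q\in T\setminus S$ and $x(\tilde\tau_q)\in N$. Then*
$$\mathbb E_{\mathbf p}\,\mathbb E\Big[\prod_tf_t(x_{\mathbf p}(\tilde t))-\prod_tf_t^\flat(x_{\mathbf p}(\tilde t))\Bigm|\mathcal D_T\Big]\ll K_1^{|T|}\varepsilon^{\theta},$$
*where the products run over the targets at $T$ and at the sources.*

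*Proof. Step 1: expansion into characters.* Put $N_0=\Gamma$, $N_1=N$, and $N_{j+1}=[N,N_j]$ for $j\ge1$. Then $[N_i,N_j]\subset N_{i+j}$. For $j\ge1$, the group $N_j/N_{j+1}$ is an $\mathbb F_\ell$-vector space spanned by the commutators $[g_{i_1},[g_{i_2},\dots,g_{i_j}]]$.

Say that $f$ has *depth* $j\ge1$ if $f(ng)=e(\alpha(n))f(g)$ for all $n\in N_j$, where $\alpha$ is a nonzero functional on $N_j/N_{j+1}$. Functions on $\Gamma/N$ have depth $0$. By successive Fourier expansion, any $f$ bounded by $1$ is the sum of $f^\flat$ and $O(1)$ functions of positive depth, each bounded by $1$. It therefore suffices to bound the average of a product in which every factor has a depth, and the largest depth is $j\ge1$.

*Step 2: a linked tuple.* Because the values $g_i$ are repeated, we can renumber the sources so that one of the following holds.

- **Case I.** The source function $f_1$ has depth $j$, with functional $\alpha_1$. We put $d=j+1$, and $\alpha_1([g_2,[g_3,\dots,g_d]])\ne0$.
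- **Case II.** All source functions have depth less than $j$, and $f_{t_0}$ has depth $j$ for a target $t_0$ at $T$. We put $d=j$, and $\alpha_{t_0}([g_1,[g_2,\dots,g_d]])\neq0$.

Fix $p_{d+1},\dots,p_r$, add them to $T$, extend $x$ accordingly, and condition on the enlarged $\mathcal D_T$. Now $\mathbf p=(p_1,\dots,p_d)$.

In both cases, each $f_t$ at $T$ transforms under $N_d$ by a possibly zero functional $\alpha_t$ on $N_d/N_{d+1}$. If $d\ge2$, each $f_i$ with $i\le d$ transforms under $N_{d-1}$ by a possibly zero functional $\alpha_i$ on $N_{d-1}/N_d$. If $d=1$, then $f_1$ has depth $0$.

*Step 3: the cube group.* Write $[d]=\{1,\dots,d\}$. For $J\subset[d]$ and $n\in\Gamma$, let $n^J$ be the function on subsets $I\subset[d]$ that equals $n$ if $J\subset I$, and equals $1$ otherwise. Under pointwise multiplication,
$$[n^J,n'^{J'}]=[n,n']^{J\cup J'}. \tag{5.1}$$
Let $\mathcal K$ be generated by the $n^J$ with $n\in N_{|J|}$. Let $\mathcal K^+$ be generated by those with $n\in N_{|J|+1}$. By (5.1), $\mathcal K^+$ is normal in $\mathcal K$.

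Order the subsets $J$ from left to right by decreasing $\sum_{i\in J}2^i$. By (5.1), each initial segment generates a normal subgroup. So every element of $\mathcal K$ is an ordered product $\prod_Jn_J^J$ with $n_J\in N_{|J|}$.

The value of this product at $I$ is $\prod_{J\subset I}n_J$. Thus $n_J$ is unique, and is determined by the values at the subsets of $J$. The same holds for $\mathcal K^+$. Consequently $W=\mathcal K/\mathcal K^+$ has coordinates $\nu_J=n_J\bmod N_{|J|+1}$.

We have $W=M^\circ\rtimes W'$, where $M^\circ$ is generated by the factors with $d\in J$, and $W'$ by the others. If $d\in J\cap J'$, then $|J|+|J'|>|J\cup J'|$. So $M^\circ$ is an $\mathbb F_\ell$-vector space, on which the $\nu_J$ with $d\in J$ are linear. For $u\in M^\circ$ and $w\in W'$, our ordering gives $\nu_J(uw)=\nu_J(u)$ if $d\in J$, and $\nu_J(uw)=\nu_J(w)$ otherwise.

Define $\mathbf x_{\mathbf p}:F\to\mathcal K$ by $\tilde s\mapsto x(\tilde s)^\emptyset$ for basic $s$ at $T$, by $\tilde\tau_{p_i}\mapsto g_i^{\{i\}}$, and by killing the other free generators. Its value at $[d]$ is $x_{\mathbf p}$. Its value at $I$ depends only on $(p_i)_{i\in I}$.

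Write $n_J(t)$ and $\nu_J(t)$ for the coordinates of $\mathbf x_{\mathbf p}(\tilde t)$. Once all random choices are fixed, $n_J(t)$ depends only on $(p_i)_{i\in J}$ when $t$ is at $T$. Likewise $n_J(\sigma_{p_i})$ depends only on the sources indexed by $J\cup\{i\}$.

*Step 4: Cauchy–Schwarz.* Suppose $d\ge2$. We have $x_{\mathbf p}(\tilde t)=\prod_Jn_J(t)$. For $t$ at $T$, pull the leftmost factor $n_{[d]}$ out of $f_t$. For $t=\sigma_{p_i}$, work modulo $N_d$. Then $n_{[d]}$ disappears, and $n_{[d]\setminus\{i\}}$ commutes with the factors to its left, since they lie in $N$. So it can be pulled out of $f_i$.

Our product thus equals $e(\Theta(\mathbf p))\,\Xi(\mathbf p)$, where
$$\Theta(\mathbf p)=\sum_{t\text{ at }T}\alpha_t(\nu_{[d]}(t))+\sum_{i=1}^d\alpha_i\big(\nu_{[d]\setminus\{i\}}(\sigma_{p_i})\big).$$
Here $|\Xi|\le1$, and $\Xi$ is a function of $O(|T|)$ elements of $\Gamma$, each independent of at least one $p_i$.

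Split the average according to the values of these elements. This gives $O(1)^{|T|}$ terms of the form $\mathbb E_{\mathbf p}\,e(\Theta)\prod_iu_i$, where $|u_i|\le1$ and $u_i$ is independent of $p_i$. Applying Cauchy–Schwarz once in each variable gives
$$\Big|\mathbb E_{\mathbf p}\,e(\Theta)\prod_iu_i\Big|^{2^d}\le\mathcal B:=\mathbb E_{\mathbf p^0,\mathbf p^1}\,e\Big(\sum_{\omega\in\{0,1\}^d}(-1)^{|\omega|}\Theta(p_1^{\omega_1},\dots,p_d^{\omega_d})\Big).$$
By Jensen's inequality, it remains to show that $\mathbb E[\mathcal B\mid\mathcal D_T]\ll\varepsilon$.

*Step 5: oscillation.* Boxes with $p_i^0=p_i^1$ for some $i$ contribute $O(\varepsilon)$. For the other boxes, fix all entries except $p=p_d^0$. Let $T'$ be $T$ together with the fixed entries, and condition on $\mathcal D_{T'}$. The terms with $\omega_d=1$ are now constant.

Index the other terms by $\omega\in\{0,1\}^{d-1}$. Each gives a homomorphism $F\to M^\circ\rtimes W'$. This consists of a homomorphism $\rho_\omega:F_{T'}\to W'$ and a cocycle, which sends $\tilde\tau_p$ to $g_d^{\{d\}}$ and kills the other free generators.

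Put $\rho=(\rho_\omega)_\omega$, and let $H$ be its image. Let $M\subset\bigoplus_\omega M^\circ$ be the $H$-submodule generated by $m=(g_d^{\{d\}})_\omega$. The sum over $p$ now has the form in Proposition 4.1. The terms involving $\alpha_d$ make up $\beta$. The functionals are
$$\lambda_t(u)=\sum_\omega(-1)^{|\omega|}\alpha_t(\nu_{[d]}(u_\omega))\qquad(t\text{ at }T),$$
$$\lambda_{\sigma_{p_i^\epsilon}}(u)=\sum_{\omega:\ \omega_i=\epsilon}(-1)^{|\omega|}\alpha_i(\nu_{[d]\setminus\{i\}}(u_\omega))\qquad(i<d,\ \epsilon\in\{0,1\}),$$
and the functional at $p_d^1$ is zero.

To check that one of them is nonzero, let $J=\{2,\dots,d-1\}$ in Case I and $J=\{1,\dots,d-1\}$ in Case II. Consider
$$m'=\prod_{i\in J}\big(\rho(\tilde\tau_{p_i^0})-1\big)\,m\in M,$$
with the factors in increasing order. Its $\omega$-component vanishes unless $\omega_i=0$ for all $i\in J$. In that case (5.1) shows that the component is $\gamma^{J\cup\{d\}}$, where $\gamma$ is the commutator from Step 2. Hence $\lambda_{\sigma_{p_1^0}}(m')=\alpha_1(\gamma)\ne0$ in Case I, and $\lambda_{t_0}(m')=\alpha_{t_0}(\gamma)\neq0$ in Case II.

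If $\delta=1$, we are in Case II with $t_0=\sigma_q$ and $x(\tilde\tau_q)\in N$. Then $x(\tilde\tau_q)^\emptyset\in\mathcal K^+$, so $\rho(\tilde\tau_q)=1$. Proposition 4.1 therefore applies for either value of $\delta$, and gives the required bound.

Finally suppose $d=1$. Up to a factor of modulus at most $1$ determined by $\mathcal D_T$, our product is $f_1(\nu_\emptyset(\sigma_{p_1}))\,e(\sum_t\alpha_t(\nu_{\{1\}}(t)))$. Proposition 4.1 applies to it directly, with the same $\rho$, $M$ and $\lambda_t$. ∎

We now deduce a statement that involves no random choices. Let $\psi:\Pi_T\to\Gamma/N$ be surjective. For $v\in T$, let $\Sigma_v$ be a conjugation-stable set of homomorphisms $\Pi_v\to\Gamma$. For $p\in\mathcal P_i$, let $\Sigma_p$ consist of the homomorphisms whose inertia image is conjugate to $\langle g_i\rangle$. Put
$$m_v=\frac1{|N|}\#\{f\in\Sigma_v:f\text{ lifts }\psi\}.$$
Let $n(\mathbf p)$ count the lifts $\varphi:G_k\to\Gamma$ of $\psi$ that satisfy these local conditions at $T\cup\mathbf p$ and are unramified elsewhere. Let $\omega(\psi)$ be the number of primes outside $S$ at which $\psi$ ramifies.

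**Corollary 5.2.** *Put $m(\mathbf p)=|N|\prod_{v\in T\cup\mathbf p}m_v$. If $\delta=0$, then*
$$\mathbb E_{\mathbf p}\,n(\mathbf p)=\mathbb E_{\mathbf p}\,m(\mathbf p)+O(K_1^{|T|}\varepsilon^\theta).$$
*If $\delta=1$, then $\mathbb E_{\mathbf p}\,n(\mathbf p)\ll|N|^{\omega(\psi)}\mathbb E_{\mathbf p}\,m(\mathbf p)+K_1^{|T|}\varepsilon^\theta$.*

*Proof.* Every $\varphi$ counted is surjective. Indeed, a maximal subgroup containing its image would be normal, so it would contain every $g_i$, and hence $N$. This contradicts the surjectivity of $\psi$.

Let $Q_i$ be the set of generators of conjugates of $\langle g_i\rangle$. Under the random markings, the elements $\varphi(\tau_{p_i})$ are independent and uniform in the $Q_i$. So $n(\mathbf p)/\prod|Q_i|$ is the expected number of these $\varphi$ with $\varphi(\tau_{p_i})=g_i$ for all $i$. This remains true conditional on $\mathcal D_T$.

There are $|N|^{|T|}\prod_{v\in T}m_v$ collections $(\varphi_v)_{v\in T}$ of local lifts with $\varphi_v\in\Sigma_v$. For each collection, define $x$ by its values on the basic generators. By Lemma 3.2, the collection comes from a global $\varphi$ with $\varphi(\tau_{p_i})=g_i$, necessarily unique, exactly when
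$$x_{\mathbf p}(\tilde t)=\varphi_v(t)\ \text{ for every target }t\text{ at each }v\in T,\qquad[x_{\mathbf p}(\tilde\sigma_{p_i}),g_i]=1\ \text{ for all }i.$$

Suppose $\delta=0$, and apply Proposition 5.1 to the indicators of these conditions. Note that $x_{\mathbf p}\bmod N=\psi\circ\pi$. So each of the $|T|-1$ targets at $T$ contributes $1/|N|$. The $i$-th source contributes
$$|N|^{-1}\#\{s\in\psi(\sigma_{p_i}):[s,g_i]=1\}.$$
Since $\psi$ is surjective, the mean of this over the marking of $p_i$ is $m_{p_i}/|Q_i|$. Summing over the collections and enlarging $K_1$ proves the first assertion.

Suppose $\delta=1$. For the targets at $S$, at the primes ramified in $\psi$, and at the sources, first enlarge the set of allowed values to the union of the $N$-cosets that it meets. This affects $\omega(\psi)+O(1)$ targets, and multiplies each coset average by at most $|N|$. Proposition 5.1 then gives the upper bound. ∎

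## 6. Chebotarev's theorem outside a sparse set

We obtain uniform sets of primes from the large sieve, amplified by taking powers. This is Linnik's method; compare [DK] and [LS].

Let $X$ be large and put $\mathcal L=\log X$. Fix $0<\eta<1$ and $A,B>0$, and put $Z=\exp(\mathcal L^\eta)$. A prime is *small* if its norm is at most $Z$, and *large* otherwise. Cover $(Z,2X]$ by consecutive *blocks* $(u,(1+\mathcal L^{-B})u]$, starting at $u=Z$.

Consider the nontrivial irreducible Artin characters $\chi$ of $G_k$ whose image is supersolvable of order at most $D$. Let $\mathfrak f(\chi)$ be the product of the primes outside $S$ at which $\chi$ ramifies. The conductor of $\chi$ has norm $\ll|\mathfrak f(\chi)|^{O(1)}$.

Define a completely multiplicative function $\chi^*$ on ideals. Put $\chi^*(p)=0$ if $p\in S$, $p\mid\mathfrak f(\chi)$ or $|p|\le4D^2$. Otherwise put $\chi^*(p)=\chi(\mathrm{Frob}_p)$. Call $\chi$ *bad* if
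$$\Big|\sum_{|p|\le u}\chi^*(p)\Big|>u\mathcal L^{-A}$$
for some block endpoint $u$.

**Lemma 6.1.** *(a) For fixed $B'$ and large $X$, no bad $\chi$ has $|\mathfrak f(\chi)|\le\mathcal L^{B'}$.*

*(b) For $2\le Q\le\exp(\mathcal L^2)$, the number of bad $\chi$ with $|\mathfrak f(\chi)|\le Q$ is at most $\mathcal L^{O(1+\log Q/\log Z)}$.*

*Proof.* Part (a) follows from (2.2).

For (b), recall that supersolvable groups are monomial. So for $\chi\ne\chi'$, the function $L(w,\chi\otimes\bar\chi')$ is a product of entire Hecke $L$-functions. On $\mathrm{Re}\,w\ge3/4$, the series $\sum\chi^*\overline{\chi'^*}(\mathfrak n)|\mathfrak n|^{-w}$ equals this function times a holomorphic Euler product of size $Q^{O(1)}$. Mellin inversion and the convexity bound give a constant $K_2\geq1$ such that, for $U\ge3$,
$$\sum_{\mathfrak n}\chi^*\overline{\chi'^*}(\mathfrak n)\exp(-|\mathfrak n|/U)\ll U^{3/4}Q^{K_2}.$$
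For $\chi=\chi'$ the sum is $\ll U(\log U)^D$, by Rankin's trick and $|\chi^*(p)|^2\le D$.

Suppose that $R$ characters are bad at the same endpoint $u$. Put $s=\lceil8K_2\log Q/\log u\rceil$ and $U=u^s$. Write
$$\Big(\sum_{|p|\le u}\chi^*(p)\Big)^s=\sum_{|\mathfrak n|\le U}r(\mathfrak n)\chi^*(\mathfrak n).$$
The coefficients are independent of $\chi$, and $\sum r(\mathfrak n)^2\le s^sU$. Apply the Hilbert space inequality
$$\sum_i|\langle v,v_i\rangle|^2\le\|v\|^2\max_i\sum_j|\langle v_i,v_j\rangle|.$$
It gives
$$RU^2\mathcal L^{-2As}\ll s^sU\big(U(\log U)^D+RU^{7/8}\big).$$

For large $X$ we have $s\mathcal L^{2A}\le u^{1/16}$, so the last term is absorbed by the left side. Thus $R\le\mathcal L^{O(s)}$. Finally, there are $O(\mathcal L^{B+1})$ endpoints. ∎

Call a large prime *exceptional* if it is a prime factor of maximal norm of some $\mathfrak f(\chi)$, where $\chi$ is bad and $\mathfrak f(\chi)$ has at most $(\log\mathcal L)^2$ prime factors. Taking $Q=Y^{(\log\mathcal L)^2}$ in Lemma 6.1(b) gives
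$$\#\{p\text{ exceptional}:|p|\le Y\}\le Y^{1/2}\qquad(Z\le Y\le3X). \tag{6.1}$$

Let $\omega(\mathfrak f)$ be the number of prime factors of $\mathfrak f$. Both parts of the lemma, with dyadic summation, give
$$\sum_{\chi\text{ bad},\ |\mathfrak f(\chi)|\le2X}\frac{K^{\omega(\mathfrak f(\chi))}}{|\mathfrak f(\chi)|}\ll\mathcal L^{-B'}\qquad\text{for all fixed }K,B'. \tag{6.2}$$

For a block $I$ starting at $u$, let $\mathcal P(I)$ be the set of nonexceptional primes of $P$ with norm in $I$. By (2.2) for $k(\mu_\ell)$, the prime ideal theorem and (6.1), we have $|\mathcal P(I)|\gg u\mathcal L^{-B-1}$.

A test function vanishes at the primes outside $S\cup P$. It is also a bounded linear combination of nontrivial irreducible characters. Hence:

**(6.3)** *If $|T\setminus S|\le(\log\mathcal L)^2$ and no bad character is unramified outside $T$, then $\mathcal P(I)$ is $O(\mathcal L^{B+1-A})$-uniform for $T$.*

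## 7. Proof of Theorems A and B

### 7.1. Ramification data

A *type* is a conjugacy class of nontrivial cyclic subgroups of $G$. It is *minimal* if these subgroups are generated by elements of $C$. A *datum* $\mathfrak r$ consists of:

- a conjugacy class of homomorphisms $G_{k_v}\to G$ for each $v\in S$;
- a finite set $\mathrm{supp}\,\mathfrak r$ of primes outside $S$, with a type $\mathfrak r_p$ at each. Minimal types are allowed only at primes of $P$.

Write $\omega(\mathfrak r)=|\mathrm{supp}\,\mathfrak r|$. The height $\mathrm{ht}(\mathfrak r)$ is the product of the local heights at $S$ and a factor $|p|^{i/a}$ for each type of index $i$. So a minimal type contributes $|p|$, and any other type contributes at least $|p|^{1+1/a}$. Every homomorphism $G_k\to G$ has a datum of the same height.

Let $N\trianglelefteq\Gamma$ and $\psi\in\mathrm{Sur}(G_k,G/N)$. Let $n(\mathfrak r,\psi)$ count the lifts of $\psi$ to $G$ with datum $\mathfrak r$. Let $m_v$ be $1/|N|$ times the number of local lifts at $v$ that agree with $\mathfrak r$. Outside $S\cup\mathrm{supp}\,\mathfrak r$, agreement means being unramified. Put $m(\mathfrak r,\psi)=|N|\prod_vm_v$. Then
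$$\Phi_\psi(s)=\sum_{\mathfrak r}m(\mathfrak r,\psi)\,\mathrm{ht}(\mathfrak r)^{-s}.$$

Both $n$ and $m$ vanish unless $\psi$ is unramified outside $S\cup\mathrm{supp}\,\mathfrak r$. By Burnside's basis theorem, applied to each Sylow subgroup, there are $O(|G|^{\omega(\mathfrak r)})$ homomorphisms to any quotient of $G$ with such ramification. Hence, with $K_0=|G|^3$,
$$\sum_\psi\Big(n(\mathfrak r,\psi)+|G|^{\omega(\psi)}m(\mathfrak r,\psi)\Big)\ll K_0^{\omega(\mathfrak r)}. \tag{7.1}$$

**Lemma 7.1.** *Let $w_p$ be uniformly bounded nonnegative weights on types, and let $w_p^{\min}$ be the total weight of the minimal types. For $Y\ge1$,*
$$\sum_{\mathrm{ht}(\mathfrak r)\le Y}\ \prod_{p\in\mathrm{supp}\,\mathfrak r}w_p(\mathfrak r_p)\ll\frac Y{\log2Y}\exp\Big(\sum_{|p|\le Y}\frac{w_p^{\min}}{|p|}\Big).$$
*The constant depends on the weights only through their upper bound.*

*Proof.* For data with only minimal types, this is the standard upper bound for nonnegative multiplicative functions [T, Chapter III.3]. In general, fix the nonminimal part, of height $h$, and apply that bound at $Y/h$. We have $1/\log(2Y/h)\ll_\epsilon h^\epsilon/\log2Y$. The weighted sum of $h^{-1+\epsilon}$ over all nonminimal parts converges for small $\epsilon$. ∎

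For $p\notin S$ unramified in $\psi$, let $\beta_\psi(p)$ be the sum of $m_p$ over the minimal types. Thus
$$\beta_\psi(p)=\frac1{|N|}\#\{(g,s):g\in C\cap N,\ s\in\psi(\mathrm{Frob}_p),\ sgs^{-1}=g^{|p|}\}.$$
Put $\beta_\psi(p)=0$ at the other primes.

Then $\beta_\psi$ is a permutation character. It comes from the action of $G_k$ on the $N$-conjugacy classes in $C\cap N$, by conjugation through $\psi$ twisted by the inverse cyclotomic character modulo $\ell$. The groups $\Gamma/N$ and $\mathrm{Gal}(k(\mu_\ell)/k)$ have coprime orders, so $G_k$ surjects onto their product. The mean $b(N)$ of $\beta_\psi$ is therefore the number of cyclotomic orbits of $G$-conjugacy classes in $C\cap N$. With $N_*=\langle C\rangle$, we get
$$b(N_*)=b,\qquad b(N)\le b-1\quad\text{if }N\subsetneq N_*. \tag{7.2}$$

### 7.2. Replacing counts by local masses

Call $\mathfrak r$ *regular* if:

1. $\omega(\mathfrak r)\le K\log\mathcal L$;
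2. each large prime in its support has minimal type and lies in some $\mathcal P(I)$, and no two lie in the same block;
3. no bad $\chi$ has $\mathfrak f(\chi)$ composed only of small primes of the support.

For $K$ and $B$ sufficiently large, and for any fixed $A$,
$$\sum_{\mathfrak r\text{ irregular},\ \mathrm{ht}(\mathfrak r)\le2X}K_0^{\omega(\mathfrak r)}\ll X/\mathcal L. \tag{7.3}$$

To prove this, note that Lemma 7.1 bounds the sum over all data of height at most $Y\le2X$ by $Y\mathcal L^{O(1)}$. The exponent depends only on $G$.

For failures of (1), insert the factor $2^{\omega(\mathfrak r)-K\log\mathcal L}$. For the other failures, factor out the offending primes. Relative to $X\mathcal L^{O(1)}$, the savings are:

- $Z^{-1/a}$ for a large prime of nonminimal type;
- $Z^{-1/2}$ for an exceptional prime, by (6.1);
- $\mathcal L^{1-B}$ for two primes in one block;
- an arbitrary power of $\mathcal L$ for a failure of (3), by (6.2).

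This proves (7.3).

Put $r_0=(c+1)|G|$. Call a type *abundant* in a regular datum $\mathfrak r$ if it occurs at $r_0$ or more large primes. Let $N(\mathfrak r)\subset N_*$ be the normal subgroup generated by the abundant types. Maximal subgroups of $G$ are normal, so a homomorphism with datum $\mathfrak r$ is surjective if and only if it is surjective modulo $N(\mathfrak r)$.

For each abundant type, take its $r_0$ smallest large primes as sources. Assign elements $g_i$ to them so that every generator of every subgroup of that type is used at least $c+1$ times.

The *cell* of $\mathfrak r$ is obtained by letting each source range over its set $\mathcal P(I)$, keeping everything else fixed. By (2), the cells partition the regular data. The group $N(\mathfrak r)$ is constant on a cell, and the height varies by a factor $1+O(\mathcal L^{-B})$.

Given a cell, let $T$ consist of $S$ and the primes of the support that are not sources. Add to $T$ boundedly many primes from the sets $\mathcal P(I)$. No bad character $\chi$ is unramified outside the resulting set. Indeed, by (3) such a $\chi$ would ramify at a large prime, and by (1) the largest prime factor of $\mathfrak f(\chi)$ would then be exceptional. So (6.3) verifies the hypotheses of §5 with $\varepsilon\asymp\mathcal L^{B+1-A}$.

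Apply Corollary 5.2 to the $\Gamma$-component of each surjection $\psi:G_T\to G/N(\mathfrak r)$. The other Sylow components of a lift are determined by $\psi$. By (1), the total error for a cell is at most its cardinality times $\mathcal L^{O(K)}\varepsilon^\theta$. For $A$ sufficiently large, the errors from all cells of height at most $2X$ sum to $O(X/\mathcal L)$.

Let $\mathcal N(X)$ be the number of surjections $G_k\to G$ of height at most $X$. Put
$$\mathcal M(Y)=\sum_{\substack{\mathfrak r\text{ regular}\\ \mathrm{ht}(\mathfrak r)\le Y}}\ \sum_{\psi\in\mathrm{Sur}(G_k,G/N(\mathfrak r))}m(\mathfrak r,\psi).$$
Let $\mathcal M'(Y)$ be the same sum with the extra weight $|G|^{\omega(\psi)}$.

Sum over the cells contained in $\{\mathrm{ht}\le X\}$, and over the cells meeting it. For some $X_\pm=(1+o(1))X$, we obtain
$$\mathcal M(X_-)-O(X/\mathcal L)\le\mathcal N(X)\le\mathcal M(X_+)+O(X/\mathcal L)\qquad(\delta=0). \tag{7.4}$$
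For either value of $\delta$, we obtain
$$\mathcal N(X)\ll\mathcal M'(2X)+X/\mathcal L. \tag{7.5}$$

### 7.3. The terms with $N(\mathfrak r)\ne N_*$

Fix $N\subsetneq N_*$, and consider regular data with $N(\mathfrak r)=N$. Let $\mathfrak r_1$ be the part of $\mathfrak r$ at the large primes whose type lies in $N$. Let $\mathfrak r_0$ be the rest. Then $\mathfrak r_0$ has at most $r_0|G|$ large primes. If $m(\mathfrak r,\psi)\ne0$, then $\psi$ is unramified outside $S\cup\mathrm{supp}\,\mathfrak r_0$.

Fix a pair $(\mathfrak r_0,\psi)$ that occurs. By regularity, $\beta_\psi$ has no bad constituent. Summing over blocks, with $A>B+2$, gives
$$\sum_{Z<|p|\le2X}\frac{\beta_\psi(p)}{|p|}\le b(N)\log\mathcal L+O(1).$$
Put $Y=2X/\mathrm{ht}(\mathfrak r_0)$. By Lemma 7.1 and (7.2), the sum over $\mathfrak r_1$ of the product of its local masses is $\ll Y\mathcal L^{b-1}/\log2Y$. The remaining factors of $\mathcal M'$, summed over $\psi$, contribute $O(K_0^{\omega(\mathfrak r_0)})$.

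Since $\mathfrak r_0$ has boundedly many large primes, $K_0^{\omega(\mathfrak r_0)}\ll_\eta\prod_{p\in\mathrm{supp}\,\mathfrak r_0}w_p$. Here $w_p=K_0$ for small $p$, and $w_p=\eta$ for large $p$. Choose $\eta=1/(2|G|(K_0+1))$. Lemma 7.1 then gives
$$\sum_{\mathrm{ht}(\mathfrak r_0)\le U}K_0^{\omega(\mathfrak r_0)}\ll\frac{U\mathcal L^{1/2}}{\log2U}\qquad(1\le U\le4X).$$
Summing over dyadic ranges of $\mathrm{ht}(\mathfrak r_0)$, the contribution to $\mathcal M'(2X)$ is
$$\ll X\mathcal L^{b-1/2}\sum_{U=2^i\le2X}\frac1{\log(2U)\log(4X/U)}\ll X\mathcal L^{b-3/2}\log\mathcal L. \tag{7.6}$$

### 7.4. The main term

For $\psi\in\mathrm{Sur}(G_k,G/N_*)$, put
$$\mathcal M_\psi(Y)=\sum_{\mathrm{ht}(\mathfrak r)\le Y}m(\mathfrak r,\psi),$$
where the sum is over all data.

*Fixed $\psi$.* The permutation character $\beta_\psi$ has $b$ orbits. So $\Phi_\psi$ is a product of $b$ Dedekind zeta functions and an Euler product that converges absolutely on a half-plane extending to the left of $\mathrm{Re}\,s=1$. Delange's Tauberian theorem gives
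$$\mathcal M_\psi(Y)=(c_\psi+o(1))\,Y(\log Y)^{b-1}. \tag{7.7}$$
Moreover $c_\psi>0$ whenever $\psi$ lifts locally at every place.

For $Y=X_\pm$, formula (7.7) still holds if we restrict to regular $\mathfrak r$ with $N(\mathfrak r)=N_*$. The irregular data are negligible by (7.1) and (7.3). If $N(\mathfrak r)\neq N_*$, then some minimal type occurs at fewer than $r_0$ large primes. The local mass of that type is a function of $\mathrm{Frob}_p$ with positive mean $b'$. Halve this mass at the large primes, at the cost of a factor $2^{r_0}$. Lemma 7.1 then bounds the contribution by $O_\psi(X\mathcal L^{b-1-(1-\eta)b'/2})$.

*Uniformity in $\psi$.* Let $\mathfrak f$ be the product of the primes outside $S$ at which $\psi$ ramifies. Use the trivial bound for $|p|\le\exp(|\mathfrak f|^\epsilon)$, and (2.2) beyond that point. This gives
$$\sum_{|p|\le2X}\frac{\beta_\psi(p)}{|p|}\le b\log\mathcal L+|G|\,\epsilon\log|\mathfrak f|+O_\epsilon(1).$$

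If $m(\mathfrak r,\psi)\neq0$, then every prime dividing $\mathfrak f$ has nonminimal type. So these primes contribute at least $|\mathfrak f|^{1+1/a}$ to the height. Factor them out and apply Lemma 7.1, with $\epsilon$ small. We obtain
$$|G|^{\omega(\psi)}\mathcal M_\psi(2X)\ll|\mathfrak f|^{-1-1/(2a)}\,X\mathcal L^{b-1}. \tag{7.8}$$
There are $O(|G|^{\omega(\mathfrak f)})$ maps $\psi$ with a given $\mathfrak f$. So the coefficients in (7.8) are summable over $\psi$.

*Conclusion.* Estimates (7.5), (7.6) and (7.8) give $\mathcal N(X)\ll X\mathcal L^{b-1}$. Replacing $X$ by $X^{1/a}$ proves Theorem B.

By (7.6), the restricted form of (7.7), and dominated convergence using (7.8),
$$\mathcal M(X_\pm)=\Big(\sum_\psi c_\psi+o(1)\Big)X\mathcal L^{b-1},\qquad\sum_\psi c_\psi<\infty.$$
By Shafarevich's theorem [NSW, Theorem 9.6.1], there is a surjection $G_k\to G$. Its reduction modulo $N_*$ lifts locally everywhere, so the sum is positive. With (7.4), this proves Theorem A. ∎

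## References

[A] B. Alberts, *The weak form of Malle's conjecture and solvable groups*, Res. Number Theory 6 (2020).

[AB] B. Alberts, A. Bucur, *Counting number fields using multiple Dirichlet series*, arXiv:2602.23619.

[ALWW] B. Alberts, R. J. Lemke Oliver, J. Wang, M. M. Wood, *Inductive methods for counting number fields*, arXiv:2501.18574.

[BE] N. Boston, J. Ellenberg, *Random pro-$p$ groups, braid groups, and random tame Galois groups*, Groups Geom. Dyn. 5 (2011).

[DK] W. Duke, E. Kowalski, *A problem of Linnik for elliptic curves and mean-value estimates for automorphic representations*, Invent. Math. 139 (2000).

[FK] É. Fouvry, J. Klüners, *On the 4-rank of class groups of quadratic number fields*, Invent. Math. 167 (2007).

[FKo] É. Fouvry, P. Koymans, *Malle's conjecture for nonic Heisenberg extensions*, preprint (2021).

[HK] B. Host, B. Kra, *Nilpotent Structures in Ergodic Theory*, AMS, 2018.

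[K] J. Klys, *The distribution of $p$-torsion in degree $p$ cyclic fields*, arXiv preprint (2016).

[Kl1] J. Klüners, *A counter example to Malle's conjecture on the asymptotics of discriminants*, C. R. Math. 340 (2005).

[Kl2] J. Klüners, *The asymptotics of nilpotent Galois groups*, Acta Arith. 204 (2022).

[KM] J. Klüners, G. Malle, *Counting nilpotent Galois extensions*, J. reine angew. Math. 572 (2004).

[Ko] H. Koch, *Galois Theory of $p$-Extensions*, Springer, 2002.

[KP] P. Koymans, C. Pagano, *On Malle's conjecture for nilpotent groups*, Trans. Amer. Math. Soc. Ser. B 10 (2023).

[LO] J. Lagarias, A. Odlyzko, *Effective versions of the Chebotarev density theorem*, in Algebraic Number Fields, Academic Press, 1977.

[LS] R. J. Lemke Oliver, A. Smith, *Faithful Artin induction and the Chebotarev density theorem*, preprint (2024).

[M] G. Malle, *On the distribution of Galois groups, II*, Experiment. Math. 13 (2004).

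[NSW] J. Neukirch, A. Schmidt, K. Wingberg, *Cohomology of Number Fields*, 2nd ed., Springer, 2008.

[Sm] A. Smith, *$2^\infty$-Selmer groups, $2^\infty$-class groups, and Goldfeld's conjecture*, arXiv:1702.02325.

[St] H. Stark, *Some effective cases of the Brauer–Siegel theorem*, Invent. Math. 23 (1974).

[SV] A. Shankar, I. Varma, *Malle's conjecture for Galois octic fields over $\mathbb Q$*, preprint (2025).

[T] G. Tenenbaum, *Introduction to Analytic and Probabilistic Number Theory*, 3rd ed., AMS, 2015.

[W] D. Wright, *Distribution of discriminants of abelian extensions*, Proc. London Math. Soc. 58 (1989).
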